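\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\eps{\varepsilon}
\newcommand\Data{{\mathcal D}}
\newcommand\Duh{{\mathcal I}}

\begin{document}

\title[Unbounded solutions of the defocusing wave equation]{Unbounded and non-classical solutions of the defocusing wave equation with smooth initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle the global regularity problem for the pure power equation $u_{tt}-\Delta u+|u|^{p-1}u=0$ in $\R^d$, $d\ge2$, for all energy-subcritical and energy-critical $p>1$. Every solution with smooth, compactly supported data is bounded on bounded time intervals if and only if $p>\frac{d-3}2$. Every such solution is of class $C^2$ if and only if $p>\frac{d+1}2$. For the energy-critical equation these conditions read $d\le6$ and $d\le4$, respectively. If $d\ge7$, the solution with generic smooth data is unbounded on every time interval $(0,T)$. The singularities are created by the nonlinear term where the solution vanishes along a light cone, and they focus at its vertex.
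\end{abstract}

\maketitle

\section{Introduction}

We study the regularity of real-valued solutions of the defocusing wave equation
\begin{equation}\label{NLW}
\begin{cases}
u_{tt}-\Delta u+|u|^{p-1}u=0\\
u(0)=u_0,\quad u_t(0)=u_1
\end{cases}
\end{equation}
in $\R^d$, $d\ge2$, where $u_0,u_1\in C_c^\infty(\R^d)$ and
\begin{equation}\label{sub}
p>1,\qquad (d-2)(p-1)\le4 .
\end{equation}
Under this condition there is a global solution of finite energy. This is due to Ginibre and Velo~\cite{GV1,GV2} in the subcritical case, and to Shatah and Struwe~\cite{SS2} in the critical case $p=\frac{d+2}{d-2}$. The global regularity problem asks whether this solution is classical, that is, of class $C^2$. A more modest question is whether it is bounded.

For sufficiently smooth nonlinearities the problem has a long history. For subcritical growth, classical solutions were obtained by J\"orgens~\cite{Jo} when $d=3$, and by Brenner and von Wahl~\cite{BW} up to $d=9$. For critical growth, regularity was proved by Struwe~\cite{Stru} and Grillakis~\cite{Gr1} when $d=3$, by Grillakis~\cite{Gr2} up to $d=5$, and by Shatah and Struwe~\cite{SS1} up to $d=7$. Tao~\cite{Tao} showed that certain systems with a specially designed smooth nonlinearity blow up when $d\ge11$. For the scalar pure power equation, blowup has recently been studied in the supercritical range~\cite{CIP,SWZ}.

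The function $f(u)=|u|^{p-1}u$ has only $p$ derivatives at the origin, unless $p$ is an odd integer. Therefore the usual persistence of regularity arguments for~\eqref{NLW} stop at about $H^{p+1}(\R^d)$. They yield no classical solution when $d\ge5$, and no pointwise bound when $d\ge7$. As far as boundedness is concerned, this looks like a defect of the method, since $f$ is rough only where $u$ is small.

It is known that a rough power does restrict the number of derivatives of a solution. For the heat and Schr\"odinger equations this was shown by Cazenave, Dickstein and Weissler~\cite{CDW}, who use an odd symmetry to keep a simple zero of the solution in place. Pineau and Taylor~\cite{PT} found the optimal Sobolev thresholds for these two equations (for the second one, when $p\ge\frac32$), and they list the wave equation among the expected applications of their method. As in these papers, our singularities originate at simple zeros. We show that for the wave equation they can destroy even the boundedness of the solution. To our knowledge, no unbounded solution of~\eqref{NLW}--\eqref{sub} with smooth data was previously known.

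Our main result answers both of the above questions.

\begin{thm}\label{Tmain}
Assume~\eqref{sub}.
\begin{enumerate}[\rm(i)]
\item The solution of~\eqref{NLW} is bounded on $[0,T]\times\R^d$ for all $T>0$ and all $u_0,u_1\in C^\infty_c(\R^d)$ if and only if $p>\frac{d-3}2$.
\item The solution of~\eqref{NLW} belongs to $C^2(\R\times\R^d)$ for all $u_0,u_1\in C^\infty_c(\R^d)$ if and only if $p>\frac{d+1}2$.
\end{enumerate}
\end{thm}

\begin{cor}\label{Ccrit}
Let $d\ge3$ and $p=\frac{d+2}{d-2}$. Smooth, compactly supported data always produce locally bounded solutions if and only if $d\le6$. They always produce classical solutions if and only if $d\le4$.
\end{cor}

\begin{rem}
Boundedness fails for every $p$ satisfying~\eqref{sub} when $d\ge7$, and for $p\le\frac32$ when $d=6$. Classical regularity fails for every such $p$ when $d\ge5$, and for $p\le\frac32$, $p\le2$, $p\le\frac52$ when $d=2,3,4$, respectively. In particular, in dimensions $5$, $6$ and $7$, a theorem on classical solutions for critical growth can hold only if the power is smoothed near $u=0$.
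\end{rem}

Theorem~\ref{Tmain} follows from two more precise statements, which involve the exponent
\begin{equation}\label{kappa}
\kappa=p-\frac{d-3}2 .
\end{equation}
We denote by $\Data$ the Fr\'echet space of pairs $(u_0,u_1)$ of smooth functions supported in the closed unit ball.

\begin{thm}\label{Tsing}
Assume~\eqref{sub}, and that $p$ is not an odd integer. Every neighborhood of $0$ in $\Data$ contains an initial value whose solution $u$ has the following properties for every $T>0$.
\begin{enumerate}[\rm(i)]
\item $u\notin C([0,T],H^{p+\frac32}(\R^d))$.
\item If $\kappa>0$, then $u\notin L^\infty((0,T),C^\gamma(\R^d))$ for all $\gamma>\kappa$.
\item If $\kappa\le2$, then $u\notin C^2([0,T]\times\R^d)$.
\item If $\kappa\le0$, then $u\notin L^\infty((0,T)\times\R^d)$. If $\kappa<0$, then moreover $u\notin L^\infty((0,T),L^b(\R^d))$ for all $b>d/|\kappa|$.
\end{enumerate}
\end{thm}

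\begin{thm}\label{Treg}
Assume~\eqref{sub} and $\kappa>0$. If $u_0,u_1\in C_c^\infty(\R^d)$, then the solution of~\eqref{NLW} belongs to $C(\R,H^s(\R^d))\cap C^1(\R,H^{s-1}(\R^d))$ for all $s<p+\frac32$. In particular, $u\in C(\R,C^\gamma(\R^d))$ for all $0<\gamma<\kappa$.
\end{thm}

Let us explain where $\kappa$ comes from. Suppose $u$ has a simple zero along a piece of the cone $t+|x|=T$. There, $f(u)$ behaves like a multiple of $f(t+|x|-T)$. Since the cone is characteristic, solving the wave equation gains only one derivative, and the resulting singularity of order $p+1$ travels along the cone. At the vertex it loses $\frac{d-1}2$ derivatives, by the classical focusing effect (see Littman~\cite{Li}). This leaves $\kappa$ derivatives. Nonlinear generation of high frequencies followed by focusing also drives the examples in~\cite{Tao}, where the nonlinearity is built for that purpose.

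Here $f$ is given, and there are three difficulties. First, the nodal set of the nonlinear solution must lie exactly on the cone, while the data remain $C^\infty$. We achieve this by solving a Goursat problem. Second, the solution must be controlled near the axis, where it may be unbounded. This is done by a weighted estimate for radial solutions. Third, other parts of the nodal set must not cancel the singularity. We exclude this by an exact formula for its strength (Theorem~\ref{Tformula}).

Although the construction is delicate, unboundedness is typical in the sense of Baire.

\begin{thm}\label{Tgen}
Assume~\eqref{sub} and $p\le\frac{d-3}2$. The initial values for which the solution of~\eqref{NLW} is unbounded on $(0,T)\times\R^d$ for every $T>0$ form a dense $G_\delta$ subset of $\Data$.
\end{thm}

\begin{rem}
Consequently, $L^\infty$ dispersive estimates, such as those proved in~\cite{Ko} for the three-dimensional critical equation, have no analogue for $d\ge7$, even for small data in $\Data$.
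\end{rem}

Our last result shows that the threshold for classical solutions depends neither on~\eqref{sub} nor on the sign of the nonlinear term.

\begin{thm}\label{Tloc}
Let $d\ge2$ and $p>1$, and fix a sign. The equation $u_{tt}-\Delta u\pm|u|^{p-1}u=0$ has a $C^2$ solution on some interval $[0,T]$, $T>0$, for every initial value in $C_c^\infty(\R^d)^2$ if and only if $p$ is an odd integer or $p>\frac{d+1}2$.
\end{thm}

Section~\ref{sRad} contains the estimates for radial solutions and the formula for the singularity. In Section~\ref{sCone} we construct solutions that vanish on a cone, and prove Theorems~\ref{Tsing} and~\ref{Tgen}. Section~\ref{sReg} contains the proofs of Theorems~\ref{Treg}, \ref{Tmain} and~\ref{Tloc}. An estimate of $f(u)$ in Sobolev spaces is proved in the Appendix.

We leave one question open. When $\kappa\le0$, Theorem~\ref{Tsing} shows that solutions with smooth data may leave $H^{p+\frac32}$, but we do not know whether they all remain in $H^s$ for every $s<p+\frac32$.

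\medskip
\noindent{\bf Notation and function spaces.}
We set $m=\frac{d-1}2$, so that $\kappa=p+1-m$. We write $r=|x|$, $\Box=\partial_t^2-\Delta$, $u[t]=(u(t),u_t(t))$, and
\[
S(t)=\frac{\sin (t|D|)}{|D|},\qquad \Duh F(t)=\int_0^tS(t-t')F(t')\,dt' .
\]
The letters $\lambda,\mu$ denote numbers in $\{1,2,4,\dots\}$. Fix a smooth, nonincreasing function $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and let $\varphi(\rho)=\chi(\rho)-\chi(2\rho)\ge0$. We set $P_{\le\lambda}=\chi(|D|/\lambda)$, $P_1=P_{\le1}$, and $P_\lambda=\varphi(|D|/\lambda)$ for $\lambda\ge2$.

Let $q=\frac{2(d+1)}{d-1}$. Strichartz's inequality~\cite{Stri} and H\"older's inequality give, with space-time Lebesgue norms,
\begin{gather}
\|z\|_{L^q}+\sup_t\|z[t]\|_{\dot H^{1/2}\times\dot H^{-1/2}}\lesssim\|z[0]\|_{\dot H^{1/2}\times\dot H^{-1/2}}+\|\Box z\|_{L^{q'}},\label{S1}\\
\|f(u)-f(v)\|_{L^{q'}}\lesssim\big\||u|^{p-1}+|v|^{p-1}\big\|_{L^{(d+1)/2}}\|u-v\|_{L^q}.\label{S2}
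\end{gather}
By a \emph{solution} we mean a function $u$ satisfying Duhamel's formula, with $u\in L^q_{\rm loc}$ and $|u|^{p-1}\in L^{(d+1)/2}_{\rm loc}$. Locally bounded weak solutions belong to this class. So do the global solutions of~\cite{GV1,GV2,SS2}, since they are locally in $L^{2(d+1)/(d-2)}$ if $d\ge3$, and in every $L^b$, $b<\infty$, if $d=2$. Applying~\eqref{S1} and~\eqref{S2} on thin slices of a backward light cone, we see that a solution is determined in such a cone by its data on the base. We refer to this as \emph{local uniqueness}.

We also use the general Strichartz estimates~\cite{KT}. Let $2\le a,b\le\infty$ satisfy $\frac2a+\frac{d-1}b\le\frac{d-1}2$ and $(a,b,d)\ne(2,\infty,3)$. Let $s\ge\frac d2-\frac db-\frac1a$, with strict inequality if $b=\infty$. Then, on a bounded time interval,
\begin{equation}\label{S3}
\|z\|_{L^aL^b}+\sup_t\|z[t]\|_{H^s\times H^{s-1}}\lesssim\|z[0]\|_{H^s\times H^{s-1}}+\|\Box z\|_{L^1H^{s-1}} .
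\end{equation}
If $s=\frac32$, the last norm may be replaced by that of $L^{q'}W^{1,q'}$.

\section{Singularities on the axis and nodal sets}\label{sRad}

In this section and the next we consider radial solutions of
\begin{equation}\label{Weq}
\Box w+\eps f(w)=0\quad\text{in }[0,2]\times\R^d,
\end{equation}
where $\eps\in\R$ is small. We assume that
\begin{equation}\label{hyp}
\kappa>0\quad\text{or}\quad(d-2)(p-1)\le4 .
\end{equation}
We use the weights $\omega=\max\{1,1/r\}$ and $\omega_\lambda=\min\{\lambda,\omega\}$. Since $1/\omega_\lambda$ is $1$-Lipschitz and at least $1/\lambda$,
\begin{equation}\label{slow}
\omega_\lambda(y)\le(1+\lambda|x-y|)\,\omega_\lambda(x).
\end{equation}
Thus bounds by powers of $\omega_\lambda$ are preserved by convolution with a Schwartz kernel at scale $1/\lambda$.

Given $\sigma$, let
\[
\beta(j)=(m+j-\sigma)_+,\qquad \nu=(p-1)\beta(0)+\beta(p).
\]
If $\sigma=p+1$, then $\nu=(p-1)(-\kappa)_++(m-1)_+$. This is less than $m+1$, because $-\kappa<\frac{d-2}2$ and so $(p-1)(-\kappa)_+<2$ by~\eqref{hyp}. We may therefore fix $\sigma<p+1$ such that
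\begin{equation}\label{sigma}
\sigma>\max\{2,p\},\quad \nu<m+1,\quad \sigma-m\notin\Z\cup(p+\Z),\quad\text{and }\sigma>m\text{ if }\kappa>0 .
\end{equation}
For functions on $[0,2]\times\R^d$ we define
\[
\|u\|_X=\sup_\lambda\|\lambda^\sigma\omega_\lambda^{-m}P_\lambda u\|_{L^\infty},\qquad
\|F\|_Y=\sup_\lambda\|\lambda^p\omega_\lambda^{-\nu}P_\lambda F\|_{L^\infty}.
\]
If $\|u\|_X\le1$, then $|\nabla^jP_\mu u|\lesssim\mu^{j-\sigma}\omega_\mu^m$. Separating $\mu\le\omega$ from $\mu>\omega$, we see that for real $0\le j<\sigma$, $j\ne\sigma-m$,
\begin{equation}\label{sum}
\sum_{\mu\le\lambda}\mu^{j-\sigma}\omega_\mu^m\lesssim\omega_\lambda^{\beta(j)} .
\end{equation}
It follows that $u(t)$ is of class $C^\gamma$ away from the origin for all $\gamma<\sigma$, and that
\begin{equation}\label{point}
|u|\lesssim\omega^{\beta(0)},\qquad|\nabla u|\lesssim\omega^{\beta(1)} .
\end{equation}
Since $\beta$ is convex and nondecreasing, $p\beta(0)\le p\beta(1)\le\nu<m+1<d$.

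\begin{lem}\label{Lnon}
We have $\|f(u)\|_Y\lesssim\|u\|_X^p$.
\end{lem}

\begin{proof}
We assume $\|u\|_X=1$ and omit the time variable. The bound for $P_1f(u)$ follows from~\eqref{point}. Let $\lambda\ge2$ and $v=P_{\le\lambda}u$. Summing over $\mu>\lambda$, and using $\omega_\lambda\le\lambda$ and $\sigma>p$, we find
\[
|u-v|\lesssim\lambda^{-\sigma}\omega_\lambda^m(\omega/\omega_\lambda)^{\beta(0)}\le\lambda^{-p}\omega_\lambda^{\beta(p)}(\omega/\omega_\lambda)^{\beta(0)} .
\]
Since $|u|+|v|\lesssim\omega^{\beta(0)}$, this yields
\[
|f(u)-f(v)|\lesssim\lambda^{-p}\omega_\lambda^\nu\max\{1,(\lambda r)^{-p\beta(0)}\}.
\]
By~\eqref{slow} and $p\beta(0)<d$, we obtain $|P_\lambda(f(u)-f(v))|\lesssim\lambda^{-p}\omega_\lambda^\nu$.

To estimate $P_\lambda f(v)$, write $p=n+\alpha$ with $n\ge1$ an integer and $0<\alpha\le1$. Fix $x,y\in\R^d$ and set
\[
\Theta=(1+\lambda|x-y|)^m,\qquad A=\omega_\lambda(x)^{\beta(0)},\qquad L=\omega_\lambda(x)^{(\beta(p)-\beta(0))/p}.
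\]
Then $A^pL^p=\omega_\lambda(x)^\nu$, and $\omega_\lambda(x)^{\beta(j)}\le AL^j$ for $0\le j\le p$ by convexity. Let $z$ lie on the segment $[x,y]$ and let $0\le j\le n$. From~\eqref{slow}, \eqref{sum} and $\min\{1,\mu|z-x|\}\le(\mu|z-x|)^\alpha$ we get
\[
|\nabla^jv(z)|\lesssim\Theta AL^j,\qquad|\nabla^jv(z)-\nabla^jv(x)|\lesssim\Theta AL^{j+\alpha}|z-x|^\alpha .
\]
In particular, $|v(z)-v(x)|\lesssim\Theta AL|z-x|$. A derivative of order $n$ of $f(v)$ is a sum of terms $f^{(i)}(v)\,\partial^{j_1}v\cdots\partial^{j_i}v$ with $1\le i\le n$ and $|j_1|+\dots+|j_i|=n$. Moreover,
\[
|f^{(i)}(s)|\lesssim|s|^{p-i},\qquad|f^{(i)}(s)-f^{(i)}(s')|\lesssim(|s|+|s'|)^{p-i-\alpha}|s-s'|^\alpha .
\]
Hence $|\nabla^nf(v)(z)-\nabla^nf(v)(x)|\lesssim(\Theta AL)^p|z-x|^\alpha$. If $Q$ is the Taylor polynomial of degree $n$ of $f(v)$ at $x$, it follows that
\[
|f(v(y))-Q(y)|\lesssim\Theta^p\,\omega_\lambda(x)^\nu|x-y|^p .
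\]
Since $P_\lambda Q=0$, we conclude that $|P_\lambda f(v)(x)|\lesssim\lambda^{-p}\omega_\lambda(x)^\nu$.
\end{proof}

We next recall the form of the propagator on radial functions. Let $B(z)$ be the mean value of $e^{izy_1}$ over the unit sphere $|y|=1$. By the standard asymptotics of Bessel functions, for $z\ge0$ we have $B(z)=\sum_\pm e^{\pm iz}B_\pm(z)$ with $|B_\pm^{(k)}(z)|\lesssim_k(1+z)^{-m-k}$, and
\begin{equation}\label{Bessel}
B(z)=c\,z^{-m}\cos\Big(z-\frac{m\pi}2\Big)+O(z^{-m-1})\quad\text{as }z\to\infty .
\end{equation}
In this section, $c$ denotes various positive constants depending only on $d$ and $p$. For radial $F$ and $\lambda\ge2$,
\begin{gather*}
P_\lambda S(\tau)F(r)=\int_0^\infty K_\lambda(\tau,r,r')F(r')\,r'^{\,2m}dr',\\
K_\lambda(\tau,r,r')=c\lambda^{2m}\int_0^\infty\varphi(\rho)\sin(\lambda\tau\rho)B(\lambda r\rho)B(\lambda r'\rho)\rho^{2m-1}d\rho .
\end{gather*}
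Integration by parts in $\rho$ gives, for every $N$,
\begin{equation}\label{kernel}
|K_\lambda(\tau,r,r')|\,r'^{\,2m}\lesssim\frac{\lambda^m\,r'^{\,m}}{(1+\lambda r)^m}\sum_{\pm,\pm}(1+\lambda|\tau\pm r\pm r'|)^{-N}.
\end{equation}
Suppose $\|F\|_Y\le1$. Since $P_\lambda=P_\lambda(P_{\lambda/2}+P_\lambda+P_{2\lambda})$, we deduce that
\begin{equation}\label{fixed}
|P_\lambda S(\tau)F(t')(r)|\lesssim\frac{\lambda^{m-p}}{(1+\lambda r)^m}\sum_{\pm,\pm}\int_0^\infty\frac{\omega_\lambda(r')^\nu\,r'^{\,m}\,dr'}{(1+\lambda|\tau\pm r\pm r'|)^{N}} .
\end{equation}

\begin{lem}\label{Llin}
If $F$ is radial, then $\|\Duh F\|_X\lesssim\|F\|_Y$.
\end{lem}

\begin{proof}
Let $\|F\|_Y=1$. The kernel of $P_1S(\tau)$ is a Schwartz function, uniformly for $0\le\tau\le2$, which settles the case $\lambda=1$.

For $\lambda\ge2$ we integrate the integrals in~\eqref{fixed} over $\tau\in[0,2]$. In the region $r'\le1$ we integrate first in $\tau$, and obtain at most $C\lambda^{-1}\int_0^1r'^{\,m-\nu}dr'\lesssim\lambda^{-1}$. In the region $r'\ge1$ we have $\omega_\lambda(r')=1$ and $r'\le r+2+|\tau\pm r\pm r'|$. Integrating first in $r'$, we obtain at most $C\lambda^{-1}(1+r)^m$. Since $\lambda(1+r)/(1+\lambda r)\le2\omega_\lambda(r)$, it follows that $|P_\lambda\Duh F|\lesssim\lambda^{-p-1}\omega_\lambda^m\le\lambda^{-\sigma}\omega_\lambda^m$.
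\end{proof}

\begin{prop}\label{Pexist}
Let $\psi^\eps$ be smooth radial initial values supported in $\{r\le3\}$, with $\psi^\eps\to\psi^0$ in $C^\infty$ as $\eps\to0$. For small $|\eps|$, equation~\eqref{Weq} has a radial solution $w^\eps\in X\cap C([0,2],L^2)$ with $w^\eps[0]=\psi^\eps$, supported in $\{r\le3+t\}$. Moreover, $w^\eps\to w^0$ in $X$.
\end{prop}

\begin{proof}
Let $W^\eps$ be the free wave with data $\psi^\eps$, so that $W^\eps\to W^0=w^0$ in $X$. Let $E$ be the set of radial functions $w$ supported in $\{r\le3+t\}$ with $\|w\|_X\le\|w^0\|_X+1$.

If $\kappa>0$, then $\beta(0)=0$ and $E$ is bounded in $L^\infty$. Otherwise $d\ge6$ and $\beta(0)\le\frac{d-5}2$, so $E$ is bounded in $L^{2(d+1)/(d-2)}$ by~\eqref{point}. In both cases $w$ is bounded in $L^q$ and $|w|^{p-1}$ is bounded in $L^{(d+1)/2}$, uniformly for $w\in E$. The set $E$ is closed in $L^q$.

For small $|\eps|$, the map $w\mapsto W^\eps-\eps\Duh f(w)$ preserves $E$ by Lemmas~\ref{Lnon} and~\ref{Llin}. It is a contraction for the $L^q$ distance by~\eqref{S1} and~\eqref{S2}. Its fixed point satisfies $\|w^\eps-W^\eps\|_X\lesssim|\eps|$. It is continuous in time with values in $\dot H^{1/2}$, hence in $L^2$.
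\end{proof}

Each $P_\lambda w^\eps$ is continuous, so the bounds defining $X$ hold at every time. In particular, $w^\eps$ and $w^\eps_r$ are continuous in $\{r>0\}$, where they converge locally uniformly as $\eps\to0$.

We now show that the leading singularity at a point of the axis is determined by the zeros of the solution on the backward light cone from that point.

\begin{thm}\label{Tformula}
Let $w=w^\eps$ be as in Proposition~\ref{Pexist}, and let $0<T<2$ and $\theta\in\R$. Then
\begin{equation}\label{formula}
\lim_{\lambda\to\infty}\lambda^\kappa(P_\lambda w)\Big(T+\frac\theta\lambda,0\Big)=c\,\eps\cos\Big(\frac{\pi p}2\Big)\Phi(\theta)\,J,
\end{equation}
where
\begin{gather*}
\Phi(\theta)=\int_0^\infty\varphi(\rho)\rho^{-\kappa-1}\cos\Big(\theta\rho+\frac{m\pi}2\Big)d\rho,\\
J=\int_Zr^mf\big(w_r(T-r,r)\big)\,dr,\qquad Z=\{0<r<T;\ w(T-r,r)=0\}.
\end{gather*}
\end{thm}

\begin{proof}
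The free wave $W^\eps$ contributes $O(\lambda^{-N})$ to $P_\lambda w$, for every $N$. It remains to consider $-\eps\int_0^{T+\theta/\lambda}I_\lambda(t')\,dt'$, where
\[
I_\lambda(t')=[P_\lambda S(\tau)f(w(t'))](0),\qquad\tau=T-t'+\theta/\lambda .
\]
Let $\nu'=(\nu-m)_+<1$. We have $\omega_\lambda(r')^\nu r'^{\,m}\le\omega_\lambda(r')^{\nu'}(1+r')^m$. Thus Lemma~\ref{Lnon}, \eqref{fixed} and~\eqref{slow} give
\[
\lambda^\kappa|I_\lambda(t')|\lesssim\omega_\lambda(|T-t'|)^{\nu'}\lesssim|T-t'|^{-\nu'} .
\]
By dominated convergence, it suffices to find the limit of $\lambda^\kappa I_\lambda(t')$ for fixed $0<t'<T$.

Set $r_0=T-t'$ and $F=f(w(t',\cdot))$. We claim that
\begin{equation}\label{expand}
F(r')=Q(r'^{\,2})+\Lambda f(r'-r_0)+o(|r'-r_0|^p)\quad\text{as }r'\to r_0,
\end{equation}
where $Q$ is a polynomial, $\Lambda=f(w_r(t',r_0))$ if $r_0\in Z$, and $\Lambda=0$ otherwise. If $r_0\in Z$, this holds with $Q=0$, because $w(t')$ is differentiable at $r_0$. If $r_0\notin Z$, then $F$ is of class $C^\gamma$ near $r_0$ for some $\gamma>p$, and~\eqref{expand} is Taylor's formula in the variable $r'^{\,2}$.

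The operator $P_\lambda S(\tau)$ annihilates polynomials in $x$, so
\[
I_\lambda(t')=\int_0^\infty K_\lambda(\tau,0,r')\,[F(r')-Q(r'^{\,2})]\,r'^{\,2m}dr' .
\]
By~\eqref{kernel}, the region $|r'-r_0|>r_0/2$ contributes $O(\lambda^{-N})$ for every $N$. In the remaining region we set $r'=r_0+z/\lambda$. There $\lambda^{-m}|K_\lambda|\lesssim(1+|z|)^{-N}$ and $\lambda^p|F-Q|\lesssim|z|^p$. By~\eqref{Bessel} and the Riemann--Lebesgue lemma, for fixed $z$,
\[
\lambda^{-m}K_\lambda(\tau,0,r')\longrightarrow c\,r_0^{-m}k(\theta-z),\qquad k(y)=\int_0^\infty\varphi(\rho)\rho^{m-1}\sin\Big(y\rho+\frac{m\pi}2\Big)d\rho .
\]
Since $\kappa+m=p+1$, we deduce from~\eqref{expand} that
\[
\lambda^\kappa I_\lambda(t')\longrightarrow c\,\Lambda\,r_0^m\int_\R k(\theta-z)f(z)\,dz .
\]
Finally, $f$ is odd, and in the sense of distributions on $\{\rho>0\}$,
\[
\int_\R f(z)\sin(z\rho)\,dz=2\Gamma(p+1)\cos\Big(\frac{\pi p}2\Big)\rho^{-p-1}.
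\]
Therefore $\int k(\theta-z)f(z)\,dz=-2\Gamma(p+1)\cos(\frac{\pi p}2)\Phi(\theta)$, and~\eqref{formula} follows.
\end{proof}

\section{Solutions that vanish on a light cone}\label{sCone}

We now construct smooth data for which $J\ne0$. We begin with the free equation. Fix a smooth, nondecreasing function $G$ on $[0,\infty)$ such that $G=-1$ on $[0,\frac14]$, $G<0$ on $[0,\frac12)$, $G=0$ on $[\frac12,1]$, and $G(r)=e^{-1/(r-1)}$ for $r>1$.

\begin{lem}\label{Lfree}
There is a smooth radial solution $U$ of $\Box U=0$ in $\R\times\R^d$ such that $U(-r,r)=G(r)$ for $r\ge0$. Moreover, $U_t(-r,r)=U_r(-r,r)<0$ for $\frac12\le r\le1$.
\end{lem}

\begin{proof}
Given $g_1\in C^\infty(\R)$, let $U(t,x)$ be the mean value of $g_1(-t-x\cdot y)-1$ over the sphere $|y|=1$. This is a smooth radial free wave, and for some constant $c>0$,
\[
U(-r,r)+1=c\,r^{1-2m}\int_0^{2r}g_1(\tau)\tau^{m-1}(2r-\tau)^{m-1}d\tau .
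\]
Thus $U(-r,r)=G(r)$ is an Abel equation of order $m$ for $\tau^{m-1}g_1(\tau)$. Its right-hand side is smooth and vanishes near $0$. Fractional differentiation of order $m$ gives a smooth solution that vanishes near $0$, which we extend by $0$ to $\tau<0$.

Along the cone we have $U_r-U_t=G'$. The equation $U_{tt}=U_{rr}+\frac{2m}rU_r$ yields
\[
\frac d{dr}\big[r^m(U_t+U_r)(-r,r)\big]=-m\,r^{m-1}G'(r).
\]
Integrating from $r=0$, we obtain the second assertion.
\end{proof}

The next step is to correct the data of $U$ so that part of its nodal set stays exactly on the cone when $\eps\ne0$.

\begin{prop}\label{Pcone}
There exist $0<\delta\le\frac18$ and initial values $\psi^\eps$ as in Proposition~\ref{Pexist} with the following properties, where $T=1+\delta$. We have $w^0(t,r)=U(t-T,r)$ for $t+r\le2$, and for small $|\eps|$,
\begin{equation}\label{vanish}
w^\eps(T-r,r)=0\quad\text{for }1-\delta\le r\le1 .
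\end{equation}
\end{prop}

\begin{proof}
We use the null coordinates $\xi=T-t-r$, $\eta=T+t-r$ in the square $R=[0,4\delta]^2$. The side $\xi=0$ is the part $1-\delta\le r\le1+\delta$ of the cone $t+r=T$. The diagonal $\xi=\eta$ is the segment $t=0$, $T-4\delta\le r\le T$. For $v=r^mw$, equation~\eqref{Weq} becomes
\begin{equation}\label{null}
v_{\xi\eta}=H_\eps(\xi,\eta,v):=\tfrac14\big(m(m-1)r^{-2}v+\eps\,r^{m(1-p)}f(v)\big).
\end{equation}
The function $V=r^mU(t-T,r)$ solves~\eqref{null} with $\eps=0$. As $\delta\to0$, the square shrinks to the point $(t-T,r)=(-1,1)$. At that point $V_\xi=-\frac12(U_t+U_r)>0$, by Lemma~\ref{Lfree}. We may thus assume $V_\xi\ge2c_0>0$ in $R$.

Let $g(\eta)$ be the value of $V$ on the side $\xi=0$. By the choice of $G$, we have $g\ge0$, $g(0)>0$, and
\begin{equation}\label{flat}
|g^{(k)}|\le C_{k,\gamma}\,g^{1-\gamma}\quad\text{for all }k\ge0,\ 0<\gamma<1 .
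\end{equation}

Given $h\ge0$, we solve~\eqref{null} in $R$ with $v=V+h$ on the two sides $\xi=0$ and $\eta=0$. This amounts to the equation
\[
v=V+h+\int_0^\xi\!\!\int_0^\eta\big[H_\eps(\cdot,v)-H_0(\cdot,V)\big].
\]
Fix $\delta$ small. For small $|\eps|$ and $h$, the contraction principle in $C(R)$ gives a solution $v\in C^1(R)$. It depends continuously on $h$, and $\|v-V\|_{C^1(R)}\lesssim|\eps|+h$. In particular $v_\xi\ge c_0$, so that
\begin{equation}\label{lower}
v(\xi,\eta)\ge g(\eta)+c_0\xi+h .
\end{equation}
If $h>0$, then $v$ is positive, hence smooth in $R$. We claim that, uniformly in $\eps$ and $h>0$,
\begin{equation}\label{tang}
|\partial_\eta^kv|\le C_{k,\gamma}\,v^{1-\gamma}\quad\text{in }R,\text{ for all }k\ge0,\ 0<\gamma<1 .
\end{equation}
This is clear for $k=0$. Suppose it holds up to the order $k-1$. A derivative in $\eta$ of $v^p$, of order at most $k-1$, is a sum of terms $Cv^{p-i}\partial_\eta^{j_1}v\cdots\partial_\eta^{j_i}v$ with $i\le k-1$. Each term is $O(v^{p-i\gamma})$ for every $\gamma \in(0,1)$, hence bounded. So $\partial_\eta^{k-1}[H_\eps(\cdot,v)]$ is bounded. Integrating~\eqref{null} in $\xi$, we obtain $|\partial_\eta^kv|\le|g^{(k)}(\eta)|+C\xi$. Now~\eqref{tang} follows from~\eqref{flat} and~\eqref{lower}.

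On the triangle $R_-=\{0\le\eta\le\xi\le4\delta\}$, the function $v$ is bounded below by a positive constant, by~\eqref{lower} and $g(0)>0$. Every point of $R_-$ is joined to the side $\eta=0$ by a segment in $R_-$ on which $\xi$ is constant. Integrating~\eqref{null} along these segments, we see by induction that each $\partial_\xi^kv$ is uniformly bounded in $R_-$. The derivatives $\partial_\eta^kv$ are bounded by~\eqref{tang}, and the mixed derivatives are then bounded by~\eqref{null}.

Letting $h\to0$, we conclude that the solution $v^\eps$ with $h=0$ is smooth in the closed triangle $R_-$, with bounds independent of $\eps$. Hence $v^\eps\to V$ in $C^\infty(R_-)$ as $\eps\to0$. In particular, the Cauchy data of $r^{-m}(v^\eps-V)$ at $t=0$ are smooth on $[T-4\delta,T]$, and tend to $0$ in $C^\infty$.

Using Seeley's extension operator~\cite{Se}, we extend these data to a pair of smooth functions of $r$, supported in $[\frac14,2]$ and tending to $0$ in $C^\infty$. We define $\psi^\eps$ as the sum of this pair and $\zeta U[-T]$. Here $\zeta$ is a radial cutoff function, equal to $1$ for $r\le2$ and to $0$ for $r\ge3$.

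In the triangle $\{0\le\xi\le\eta\le4\delta\}$, both $r^mw^\eps$ and $v^\eps$ are continuous solutions of~\eqref{null}, with the same Cauchy data on the diagonal. By d'Alembert's formula and Gronwall's inequality they coincide. On the side $\xi=0$ this gives $w^\eps(T-r,r)=G(r)$, which proves~\eqref{vanish}.
\end{proof}

\begin{prop}\label{Psing}
Assume~\eqref{hyp}, and that $p$ is not an odd integer. If $\eps\ne0$ is sufficiently small, then the solution $w^\eps$ of Proposition~\ref{Pcone} has properties {\rm(i)--(iv)} of Theorem~\ref{Tsing} on the time interval $[0,2]$.
\end{prop}

\begin{proof}
Let $T=1+\delta$, and write the integral $J$ of Theorem~\ref{Tformula} as $\int_0^Tj_\eps(r)\,dr$, with $j_\eps=0$ outside $Z$. By~\eqref{point}, $|j_\eps|\lesssim r^m\omega^\nu$ uniformly in $\eps$, and this bound is integrable.

We let $\eps\to0$ with $r$ fixed. If $r\notin[\frac12,1]$, then $w^\eps(T-r,r)\to G(r)\ne0$, so eventually $j_\eps(r)=0$. If $r\in[\frac12,1]$, then $w_r^\eps(T-r,r)\to U_r(-r,r)<0$, so eventually $j_\eps(r)\le0$. Fatou's lemma and~\eqref{vanish} give
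\[
\limsup_{\eps\to0}J\le\int_{1-\delta}^1r^mf(U_r(-r,r))\,dr<0 .
\]
Thus $J\ne0$ for small $\eps$.

Next, $\cos\frac{\pi p}2\ne0$. Also $\Phi\not\equiv0$, because $\Phi(0)$ and $\Phi'(0)$ are nonzero multiples of $\cos\frac{m\pi}2$ and $\sin\frac{m\pi}2$. It follows from~\eqref{formula} that $w=w^\eps$ satisfies
\begin{equation}\label{lowerLP}
\liminf_{\lambda\to\infty}\lambda^\kappa\|P_\lambda w\|_{L^\infty((0,2)\times\R^d)}>0 .
\end{equation}
On the other hand, $\|P_\lambda w\|_{L^\infty}$ is
\begin{itemize}
\item $o(\lambda^{\frac d2-s})$ if $w\in C([0,2],H^s)$;
\item $O(\lambda^{-\gamma})$ if $w\in L^\infty((0,2),C^\gamma)$;
\item $o(\lambda^{-2})$ if $w\in C^2([0,2]\times\R^d)$, since $w$ has bounded support;
\item $O(\lambda^{d/b})$ if $w\in L^\infty((0,2),L^b)$.
\end{itemize}
Comparison with~\eqref{lowerLP} proves (i), (ii), (iii), and also (iv) when $\kappa<0$.

If $\kappa=0$, then~\eqref{hyp} forces $d=6$ and $p=\frac32$. Then $m=\frac52$ and $\Phi(0)\ne0$, so $P_\lambda w(T,0)$ has a nonzero limit. Consequently $|P_{\le\lambda}w(T,0)|\to\infty$, and $w(T)\notin L^\infty(\R^d)$. Since $w\in C([0,2],L^2)$, this proves (iv).
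\end{proof}

Given $x_0\in\R^d$, $\ell>0$ and a small $\eps>0$, the function
\begin{equation}\label{bubble}
(|\eps|\ell^{-2})^{\frac1{p-1}}\,w^\eps\Big(\frac t\ell,\frac{x-x_0}\ell\Big)
\end{equation}
solves~\eqref{NLW} on $[0,2\ell]$. It is supported in the closed ball with center $x_0$ and radius $3\ell+t$. For fixed $\ell$, its data tend to $0$ in $C^\infty$ as $\eps\to0$. If $\eps<0$, it solves the equation with the opposite sign.

\begin{proof}[Proof of Theorem~\ref{Tsing}]
For $n\ge1$ let $x_n=(2^{-n},0,\dots,0)$ and $\ell_n=2^{-n}/100$. The balls $B(x_n,10\ell_n)$ are pairwise disjoint and lie in the unit ball. Let $u^n$ be the solution~\eqref{bubble} with parameters $x_n,\ell_n,\eps_n$. If the $\eps_n>0$ are small enough, then $\sum_nu^n[0]$ converges in $\Data$ to an element of the given neighborhood. Let $u$ be the corresponding solution.

By local uniqueness, $u=u^n$ on $[0,2\ell_n]\times B(x_n,8\ell_n)$. Hence, on $[0,2\ell_n]$, the function $u^n$ is the product of $u$ and a smooth cutoff function of $x$. Since $\ell_n\to0$, the result follows from Proposition~\ref{Psing}.
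\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tgen}]
Here $d\ge6$ and $p\le2$, so $p$ is not an odd integer. Let $E_n\subset\Data$ be the set of data whose solution satisfies $|u|\le n$ a.e.\ on $(0,\frac1n)\times\R^d$. By Baire's theorem, it suffices to show that $E_n$ is closed and has empty interior.

Suppose $u^k[0]\in E_n$ and $u^k[0]\to u[0]$ in $\Data$. The functions $u^k$ are uniformly bounded on $(0,\frac1n)\times\R^d$, and are supported in a fixed bounded set. Applying~\eqref{S1} and~\eqref{S2} on finitely many subintervals, independent of $k$, we find $u^k\to u$ in $L^q((0,\frac1n)\times\R^d)$. So $E_n$ is closed.

By dilation, every element of $\Data$ is a limit of data supported in strictly smaller balls. Let $\psi$ be such an initial value. Choose $x_0$ and $\ell<\frac1{2n}$ such that $B(x_0,10\ell)$ lies in the unit ball and does not meet the support of $\psi$. Add to $\psi$ the data of~\eqref{bubble}. By local uniqueness and Proposition~\ref{Psing}, the resulting solution is unbounded on $(0,2\ell)\times\R^d$. Letting $\eps\to0$, we see that $\psi$ is a limit of data outside $E_n$.
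\end{proof}

\section{Regularity up to the threshold}\label{sReg}

This section relies on standard arguments together with Lemma~\ref{Lcomp}. We write $\delta_hu(x)=u(x+h)-u(x)$ for $|h|\le1$.

\begin{proof}[Proof of Theorem~\ref{Treg}]
The assumptions imply $d\le6$. By time reversal, it suffices to work on an interval $[0,T]$, on which $u$ has bounded support.

\emph{Step 1: $u\in C([0,T],H^2)$.} We apply~\eqref{S1} and~\eqref{S2} to $\delta_hu$, on finitely many subintervals on which $|u|^{p-1}$ is small in $L^{(d+1)/2}$. This gives $\|\delta_hf(u)\|_{L^{q'}}\lesssim|h|$, so that $f(u)\in L^{q'}W^{1,q'}$.

Estimate~\eqref{S3} holds for $s\ge1$ with $(a,b)=(\frac{d+2}{d-2},\frac{2(d+2)}{d-2})$ if $3\le d\le6$, and with $(a,b)=(\infty,2p)$ if $d=2$. For functions with bounded support, it therefore controls the norm of $L^pL^{2p}$. Taking $s=\frac32$, we obtain $u\in L^pL^{2p}$. Moreover,
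\[
\|\delta_hf(u)\|_{L^1L^2}\lesssim\|u\|_{L^pL^{2p}}^{p-1}\|\delta_hu\|_{L^pL^{2p}} .
\]
We apply~\eqref{S3} with $s=1$ to $\delta_hu$, on subintervals on which $\|u\|_{L^pL^{2p}}$ is small. This yields $\|\delta_hf(u)\|_{L^1L^2}\lesssim|h|$. Thus $f(u)\in L^1H^1$. Hence $u\in C([0,T],H^2)$, and $u$ satisfies~\eqref{S3} with $s=2$.

\emph{Step 2: $\int_0^T\|u(t)\|_{L^\infty}^{p-\frac12}dt<\infty$.} If $d\le3$, this follows from Sobolev's embedding. If $d=4$, it follows from~\eqref{S3} with $(a,b)=(3,\infty)$.

Let $d=5$ or $d=6$. Then $p\le\frac73$, and $u\in L^2L^{12}$ by~\eqref{S3}. Since $\kappa>0$, and since $p\le2$ if $d=6$, we can choose $\gamma$ with
\[
\tfrac{d-5}2<\gamma\le\min\{1,p-1\},\qquad 2p+5\gamma\le7 .
\]
We have
\[
|\delta_h\nabla f(u)|\lesssim|u(\cdot+h)|^{p-1}|\delta_h\nabla u|+(|u|+|u(\cdot+h)|)^{p-1-\gamma}|\delta_hu|^\gamma|\nabla u| .
\]
We use the Gagliardo--Nirenberg inequality $\|\nabla u\|_{L^{24/7}}^2\lesssim\|u\|_{L^{12}}\|u\|_{H^2}$. In the first term, we estimate the factor $|\delta_h\nabla u|^\gamma$ by $\|\delta_h\nabla u\|_{L^2}\le|h|\,\|u\|_{H^2}$, and the factor $|\delta_h\nabla u|^{1-\gamma}$ by the $L^{24/7}$ norm of $\nabla u$. In the second term, we use $\|\delta_hu\|_{L^{24/7}}\le|h|\,\|\nabla u\|_{L^{24/7}}$. H\"older's inequality then bounds both terms in $L^b$, where $\frac1b=\frac{2p+5+5\gamma}{24}\le\frac12$. Since the support is bounded,
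\[
\|\delta_h\nabla f(u)\|_{L^2}\lesssim|h|^\gamma\,\|u\|_{L^{12}}^{p-\frac{1+\gamma}2}\,\|u\|_{H^2}^{\frac{1+\gamma}2}.
\]
As $p-\frac{1+\gamma}2<2$, it follows that $f(u)\in L^1H^{1+\gamma'}$ for all $\gamma'<\gamma$. We may take $2+\gamma'>\frac{d-1}2$, and then~\eqref{S3} gives $u\in L^2L^\infty$. This suffices, because $p-\frac12<2$.

\emph{Step 3.} Suppose $u\in C([0,T],H^k)$ for an integer $k\ge2$. In Lemma~\ref{Lcomp}, the exponent of the $L^\infty$ norm is less than $p-\frac12$, so Step~2 applies. If $k<p+\frac12$, the lemma gives $f(u)\in L^1H^k$, and so $u\in C([0,T],H^{k+1})$.

Starting from $k=2$, we reach the least integer $k\ge p+\frac12$. The lemma now gives $f(u)\in L^1H^{s-1}$ for all $s<p+\frac32$. The theorem follows from~\eqref{S3} and Sobolev's embedding.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tmain} and Corollary~\ref{Ccrit}]
If $\kappa>0$, then $u$ is bounded on $[0,T]\times\R^d$ by Theorem~\ref{Treg}. If $\kappa>2$, we may take $s>\frac d2+2$ in that theorem. Then $\nabla^2u$, $\nabla u_t$ and $u_{tt}=\Delta u-f(u)$ are continuous, so $u\in C^2$.

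Conversely, suppose $\kappa\le2$. An odd integer $p$ satisfying~\eqref{sub} has $p\ge3$ and $d\le4$, hence $\kappa>2$. So $p$ is not an odd integer, and Theorem~\ref{Tsing}~(iii), (iv) applies.

For $p=\frac{d+2}{d-2}$, we have $\kappa>0$ exactly when $d\le6$, and $\kappa>2$ exactly when $d\le4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tloc}]
If $p$ is an odd integer, local existence of smooth solutions is classical. If $p>\frac{d+1}2$, fix a noninteger $s\in(\frac d2+2,p+\frac32)$. Lemma~\ref{Lcomp} with $k=\lfloor s\rfloor$ gives $\|f(u)\|_{H^{s-1}}\lesssim\|u\|_{H^s}^p$ for functions supported in a fixed ball. For small $T$, the Duhamel map therefore preserves a ball of $L^\infty((0,T),H^s)$, restricted to functions supported in the domain of influence of the data. It is a contraction in $L^\infty L^2$. Its fixed point is a $C^2$ solution, as above.

Suppose now that $p\le\frac{d+1}2$ is not an odd integer. Let $d_0\le d$ be the least integer $d_0\ge2$ with $p\le\frac{d_0+1}2$. In dimension $d_0$ we have $\frac32<\kappa\le2$, so~\eqref{hyp} holds. Proposition~\ref{Psing} provides bounded solutions $w^\eps\notin C^2$ on $[0,2]\times\R^{d_0}$, for either sign of $\eps$.

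Write $x=(x',x'')\in\R^{d_0}\times\R^{d-d_0}$. Consider the data $\psi^\eps(x')\zeta(x'')$, where $\zeta$ is smooth, $\zeta=1$ for $|x''|\le3$ and $\zeta=0$ for $|x''|\ge4$. By local uniqueness, any solution of~\eqref{Weq} whose data agree with these in $B(0,10)$ equals $w^\eps(t,x')$ for $0\le t\le2$, $|x'|\le6$ and $|x''|\le1$. Such a solution is not of class $C^2$. We rescale and add these data as in the proof of Theorem~\ref{Tsing}. This gives an element of $\Data$ for which there is no $C^2$ solution on any interval $[0,T]$.
\end{proof}

\appendix

\section{Sobolev regularity of the nonlinear term}

That powers act on Sobolev spaces beyond their H\"older regularity is known; see Bourdaud and Meyer~\cite{BM}, Kateb~\cite{Ka}, and~\cite{PT}. We give a direct proof of the version used above. The integration by parts at the end is in the spirit of Lions and Villani~\cite{LV}.

\begin{lem}\label{Lcomp}
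Let $p>1$, let $k\ge2$ be an integer, and let $k-1<s\le k$ with $s<p+\frac12$. If $u\in H^k(\R^d)\cap L^\infty(\R^d)$ is real-valued and supported in a fixed ball, then
\[
\|f(u)\|_{H^{s'}}\lesssim\|u\|_{L^\infty}^{p-\frac sk}\|u\|_{H^k}^{\frac sk}
\]
for all $0\le s'<s$, and also for $s'=k$ if $s=k$.
\end{lem}

\begin{proof}
By mollification we may assume that $u$ is smooth. Set $M=\|u\|_{L^\infty}$. The case $s'=0$ follows from H\"older's inequality. Let $\Delta_h^k$ be the $k$-th difference with step $0<h\le1$ in one coordinate direction. By Plancherel's formula, it suffices to prove
\begin{equation}\label{diff}
\|\Delta_h^kf(u)\|_{L^2}\lesssim h^sM^{p-\frac sk}\|u\|_{H^k}^{\frac sk}.
\end{equation}
We work on lines in that direction. Let $A_j=|u^{(j)}|$ for $1\le j<k$, and let $A_k$ be the one-dimensional maximal function of $u^{(k)}$. We claim that almost everywhere
\begin{equation}\label{pw}
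|\Delta_h^kf(u)|\lesssim h^s\Big(N+\sum_{j=2}^kM^{p-\frac sj}A_j^{\frac sj}\Big),
\end{equation}
where $N=M^{p-s}A_1^s$ if $s\le p$, and $N=|u|^{p-s}A_1^s\,1_{\{u\ne0\}}$ if $s>p$. Note that $s<2p$.

Fix $x$, and let $I=[x,x+kh]$ and $E=\max_jh^jA_j(x)$. Taylor's formula gives, for $y\in I$, $1\le i<k$ and some $C_0\ge1$,
\[
|u(y)-u(x)|\le C_0E,\qquad h^i|u^{(i)}(y)|\lesssim\max_{j\ge i}h^jA_j(x).
\]
We also have $h^{k-1}\int_I|u^{(k)}|\lesssim h^kA_k(x)$.

Suppose first that $|u(x)|>2C_0E$. Then $|u|$ is comparable to $|u(x)|$ on $I$, and
\[
\theta:=\max_j\big(h^jA_j(x)/|u(x)|\big)^{1/j}\le1 .
\]
Hence $h^i|u^{(i)}|\lesssim\theta^i|u(x)|$ on $I$ for $i<k$, and the same bound holds on average for $i=k$. By the chain rule,
\[
|\Delta_h^kf(u)(x)|\lesssim h^{k-1}\int_I|f(u)^{(k)}|\lesssim|u(x)|^p\theta^k\le|u(x)|^p\theta^s,
\]
which implies~\eqref{pw}.

Suppose next that $|u(x)|\le2C_0E$. Then $|\Delta_h^kf(u)(x)|\lesssim\min\{M,E\}^p$. Let $j$ be such that $E=h^jA_j(x)$. If $s\le jp$, we use $\min\{M,E\}^p\le M^{p-s/j}E^{s/j}$. Otherwise $j=1$ and $s>p$, and we use $E^p\lesssim|u(x)|^{p-s}E^s$. In this last case the points where $u(x)=0$ are harmless, since $u'=0$ a.e.\ on $\{u=0\}$. This proves~\eqref{pw}.

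The Gagliardo--Nirenberg inequality and the maximal theorem give
\[
\|A_j\|_{L^{2k/j}}\lesssim M^{1-\frac jk}\|u\|_{H^k}^{\frac jk},\qquad1\le j\le k .
\]
Since $s\le k$ and $\Delta_h^kf(u)$ is supported in a fixed bounded set, every term $M^{p-s/j}A_j^{s/j}$ contributes at most the right-hand side of~\eqref{diff}.

It remains to estimate $N$ when $s>p$. Let $a=2(s-p)\in(0,1)$. For $\delta>0$ set $\Psi(y)=\int_0^y(|z|+\delta)^{-a}dz$, so that $|\Psi(y)|\lesssim|y|(|y|+\delta)^{-a}$ uniformly in $\delta$. Integration by parts and H\"older's inequality yield
\begin{align*}
I_\delta:=\int(|u|+\delta)^{-a}|u'|^{2s}&=-(2s-1)\int\Psi(u)|u'|^{2s-2}u''\\
&\lesssim I_\delta^{1-\frac1s}\Big(\int|u|^{s-a}|u''|^s\Big)^{\frac1s}.
\end{align*}
Letting $\delta\to0$, we obtain $\int N^2\lesssim M^{2p-s}\int|u''|^s$. This is controlled by the term $j=2$, which we have already estimated. Thus~\eqref{diff} holds.
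\end{proof}

\end{document}
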